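\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\s}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Ext}{\operatorname{Ext}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corollary*}{Corollary}

\begin{document}
\title{Smooth Structures on $\mathbb{C}P^n$ for $n\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that the complex projective space $\CP^n$ has an exotic smooth structure for every $n\geq 4$, as conjectured by Hou, Kong and Xu. We study the stable cell structure of stunted projective spaces and use it to extend elements of the $\beta$-family from the top cell of $\CP^m$ over a long range of higher cells. The same construction shows that the number of diffeomorphism classes of manifolds homeomorphic to $\CP^n$ tends to infinity with $n$.
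\end{abstract}
\maketitle

\section{Introduction}
A closed smooth manifold $M$ is said to admit an \emph{exotic smooth structure} if some smooth manifold is homeomorphic, but not diffeomorphic, to $M$. Since Milnor found exotic structures on $\s^7$, it has been a basic problem to decide which of the standard manifolds admit one. In this paper we settle the problem for the complex projective spaces $\CP^n$ with $n\geq4$.

The problem is usually approached through a finer equivalence relation.

\begin{defn}
A \emph{smoothing} of $M$ is a pair $(N,g)$ consisting of a smooth manifold $N$ and a homeomorphism $g:N\to M$. Two smoothings are \emph{concordant} if the smooth structures they induce on $M\times\{0\}$ and $M\times\{1\}$ extend to a smooth structure on $M\times[0,1]$. We write $\mathcal{C}(M)$ for the set of concordance classes.
\end{defn}

In dimensions at least five, Kirby and Siebenmann \cite{KS} identify $\mathcal{C}(M)$ with $[M,Top/O]$. As $Top/O$ is an infinite loop space, this is an abelian group which depends only on the stable homotopy type of $M$. Basu, Kasilingam and Sarkar \cite{BKS} use this to classify the smooth structures on certain products with spheres. They split the manifold stably, compute the effect of the attaching maps with the help of Moore spectra, and pass from concordance to diffeomorphism through the normal invariants of self-homotopy equivalences. We follow the same plan for $\CP^n$, where the stable summands have arbitrarily many cells.

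The low-dimensional cases go back to Kawakubo \cite{Kaw} and Brumfiel \cite{Br}, and Kasilingam \cite{Kas} has classified the smooth structures for $5\leq n\leq8$. For $n\equiv1\pmod4$, $n\geq5$, connected sum with a homotopy sphere of non-zero $\alpha$-invariant gives an exotic structure (see \cite{FJ}). Basu and Biswas \cite{BB} study connected sums with further infinite families of homotopy spheres. Recently, Hou, Kong and Xu \cite{HKX} conjectured that $\CP^n$ admits an exotic smooth structure for every $n>3$. Using stable cohomotopy and chromatic homotopy theory at height two, they proved this for a set of $n$ of density one, and for $266$ of the congruence classes modulo $288$. We prove the conjecture in full.

\begin{thmA}
For every $n\geq4$, there is a closed smooth manifold which is homeomorphic, but not diffeomorphic, to $\CP^n$.

(Theorem A is assembled in \S\ref{final} from Theorems \ref{large}, \ref{three} and \ref{two}.)
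\end{thmA}

The smooth structures of $\CP^1$ and $\CP^3$ are unique up to diffeomorphism (see \cite{Wall} for the latter). Our methods say nothing about $\CP^2$.

The main step is to show that a single prime $p$ accounts for a proportion $1-1/p$ of all dimensions, and that these dimensions form long intervals.

\begin{thmB}
Let $p\geq5$ be a prime and let $s\geq1$. If
\[ s(p^3-p)-(p-1)^2-1\ \leq\ n\ \leq\ s(p^3-p)+p(p-1)^2-2,\]
then $\mathcal{C}(\CP^n)$ contains an element of order $p$, and $\CP^n$ admits an exotic smooth structure.

(Theorem B follows from Theorem \ref{large} and Corollary \ref{odd}.)
\end{thmB}

To prove it, we place the element $\beta_{sp}$ on the top cell of the appropriate $\CP^m$ and extend it over the higher cells. The obstructions lie in stable stems which are not known in general. We avoid them by extending a map into a generalized Moore spectrum instead. The algebraic obstruction is removed by an explicit formula involving the $p$-series of the formal group law. The remaining obstructions lie above a vanishing line.

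\begin{corollary*}
For all sufficiently large $n$, there are at least $\exp(n^{1/3}/5)$ pairwise non-diffeomorphic smooth manifolds homeomorphic to $\CP^n$.
\end{corollary*}

\subsection{Notation}
\begin{itemize}
\item $SG$ is the space of stable self-maps of spheres of degree one. We use the fiber sequences $SO\to SG\to G/O$ and $Top/O\xrightarrow{\psi}G/O\to G/Top$, with the $H$-space structures given by Whitney sum.
\item $\pi^0(X)$ is the reduced stable cohomotopy group of $X$. For a connected finite complex $X$, it is identified with $[X,SG]$ as a pointed set. It is finite for $X=\CP^n$.
\item $\CP^n_m=\CP^n/\CP^{m-1}$, and $f_m:\CP^m\to\s^{2m}$ is the degree one map.
\item Once a prime $p$ is fixed, spectra and the stable stems $\pi_k^s$ are localized at $p$, and $q=2(p-1)$. The Spanier--Whitehead dual of $X$ is $DX$.
\item $\Ext^{s,t}(L)$ stands for $\Ext^{s,t}_{BP_*BP}(BP_*,L)$. Unless stated otherwise, \emph{filtration} means Adams--Novikov filtration, and Hurewicz images are taken in $BP$-homology.
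\end{itemize}

\subsection{Organization}
In \S\ref{concordance}, we reduce the problem to stable cohomotopy and show that classes of filtration two are non-zero on the top cell of $\CP^m$. In \S\ref{stable}, we prove the extension results for stunted projective spaces. In \S\ref{smooth}, we apply them at the odd primes, treat $n\leq19$ at the prime $2$, and deduce Theorem A and the Corollary.

\section{Concordance classes and stable cohomotopy of \texorpdfstring{$\CP^n$}{CPn}}\label{concordance}

The relation between $\mathcal{C}(\CP^n)$ and stable cohomotopy is known (see \cite{Br,HKX}), and we claim no priority for this section. We include proofs of the statements that we use.

\begin{lemma}\label{exotic}
Let $n\geq3$, and let $H$ be the kernel of $[\CP^n,SG]\to[\CP^n,G/Top]$. Then $H$ is isomorphic to a subquotient of $\mathcal{C}(\CP^n)$, and there are at least $|H|/2$ diffeomorphism classes of manifolds homeomorphic to $\CP^n$. If $H\neq0$, then $\CP^n$ admits an exotic smooth structure.
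\end{lemma}
\begin{proof}
Let $x$ generate $H^2(\CP^n)$. The only terms of the Atiyah--Hirzebruch spectral sequence for $[\CP^n,SO]=\widetilde{KO}{}^{-1}(\CP^n)$ are the groups $H^{8i}(\CP^n;\Z/2)$ with $i\geq1$. They are killed by $d_2$, since $Sq^2x^{4i-1}=x^{4i}$. Hence $[\CP^n,SG]\to[\CP^n,G/O]$ is injective. By exactness, it carries $H$ into the image of $\psi_*$. Thus every element of $H$ is the normal invariant of a smoothing $(N,g)$.

A self-map of $\CP^n$ is determined up to homotopy by its effect on $H^2$. So every self-homotopy equivalence is homotopic to the identity or to complex conjugation. Consequently, a given manifold $N$ admits only two homotopy classes of homotopy equivalences to $\CP^n$, and accounts for at most two normal invariants. If $N$ is diffeomorphic to $\CP^n$, then both classes contain diffeomorphisms, and both normal invariants are zero.
\end{proof}

The group $\pi_k(G/Top)$ is $\Z,0,\Z/2,0$ for $k\equiv0,1,2,3\pmod4$, $k>0$. Since $\CP^n$ has only even cells, there are short exact sequences
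\begin{equation}\label{gtop}
0\to\pi_{2i}(G/Top)\xrightarrow{f_i^*}[\CP^i,G/Top]\to[\CP^{i-1},G/Top]\to0.
\end{equation}

\begin{cor}\label{odd}
Let $n\geq 3$. If an odd prime $p$ divides $|\pi^0(\CP^n)|$, then $p$ divides $|H|$. In this case $\mathcal{C}(\CP^n)$ contains an element of order $p$, and $\CP^n$ admits an exotic smooth structure.
\end{cor}
\begin{proof}
The group $[\CP^n,SG]$ has the same order as $\pi^0(\CP^n)$, and $[\CP^n,G/Top]$ has no odd torsion by \eqref{gtop}. As $\mathcal{C}(\CP^n)$ is finite, Lemma \ref{exotic} gives the rest.
\end{proof}

At the prime $2$ we also need to control Kervaire invariants.

\begin{lemma}\label{kervaire}
Let $m\geq4$ be a power of $2$, and let $n\geq m$. Suppose that $f\in[\CP^n,SG]$ is trivial on $\CP^{m-1}$ and non-trivial on $\CP^m$. If $n\leq2m-2$, or if $n=2m-1$ and $m\in\{4,8\}$, then $\CP^n$ admits an exotic smooth structure.
\end{lemma}
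\begin{proof}
We show by induction that $f|_{\CP^i}$ is trivial in $[\CP^i,G/Top]$ for $i\leq\min(n,2m-2)$. If this holds for $i-1$, then the image of $f|_{\CP^i}$ is $f_i^*(y)$ for some $y\in\pi_{2i}(G/Top)$. For $i$ even, $y=0$ because $f$ has finite order. For $i$ odd, $y$ is the Kervaire invariant of $f|_{\CP^i}$. By Brumfiel, Madsen and Milgram \cite{BMM}, there are classes $K_{2^j-2}\in H^{2^j-2}(SG;\Z/2)$ such that this invariant equals
\[\Big\langle v(\CP^i)^2\sum_j f^*K_{2^j-2},\ [\CP^i]\Big\rangle,\]
where $v$ is the total Wu class. If $2^j-2\leq2i\leq4m-4$, then $2^j-2\leq2m-2$, so that $f^*K_{2^j-2}=0$. Hence $y=0$. This shows that $0\neq f\in H$ when $n\leq2m-2$.

If $n=2m-1$ is $7$ or $15$, there is a class $\theta\in\pi_{2n}^s$ of Kervaire invariant one \cite{Bro}. By \eqref{gtop}, either $f$ or $f+f_n^*\theta$ lies in $H$, and both are non-trivial on $\CP^m$. In all cases Lemma \ref{exotic} applies.
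\end{proof}

To find non-zero elements of $\pi^0(\CP^m)$, we use the following results.

\begin{fact}\label{cokj}
Let $p$ be any prime.
\begin{itemize}
\item[(a)] (Sullivan; see \cite[Chapter 5]{MM}.) There is a map $C_p\to SG_{(p)}$, where $C_p$ is the cokernel of $J$ space, which is the inclusion of a factor in splittings of spaces $SG_{(p)}\simeq J_p\times C_p$ and $(G/O)_{(p)}\simeq BSO_{(p)}\times C_p$. For $p$ odd and $m\geq1$, we have $\pi_{2m}(C_p)=\pi^s_{2m}$. For $p=2$ and $k\geq1$, the map $\pi_{8k}(C_2)\to\pi_{8k}^s/\mathrm{Im}(J)$ is an isomorphism.
\item[(b)] (Hodgkin--Snaith \cite{HS}.) $\widetilde K_*(C_p;\Z/p)=0$. As $C_p$ is also rationally trivial, its reduced $v_1^{-1}BP$-homology vanishes \cite[Theorem 2.1]{RavL}.
\item[(c)] (Geometric boundary theorem \cite[Theorem 2.3.4]{Rav}.) A map of finite spectra which is zero in $BP$-homology raises the filtration of homotopy classes by at least one. On representatives in the $E_2$-term, it is given by the connecting homomorphism of the associated short exact sequence of comodules.
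\end{itemize}
\end{fact}

Since $SG$ is connected with finite homotopy groups, $SG_{(p)}$, and hence $C_p$, is a retract of $SG$.

\begin{prop}\label{detect}
Let $m\geq2$ and $\alpha\in\pi_{2m}(C_p)\subseteq\pi_{2m}^s$. If $f_m^*\alpha=0$ in $\pi^0(\CP^m)$, then $\alpha$ has filtration at least $4$.
\end{prop}
\begin{proof}
Put $X=\CP^{m-1}$, and let $h:\s^{2m-1}\to X$ be the attaching map of the top cell of $\CP^m$. Since $C_p$ is a retract of $SG$, the class $f_m^*\alpha$ is trivial in $[\CP^m,C_p]$. Hence $\alpha=\pm\gamma\circ\Sigma h$ for some $\gamma:\Sigma X\to C_p$.

Stably, $\gamma$ is an element of the torsion group $\pi_1(DX\wedge C_p)$. It therefore lifts to $\pi_2(DX\wedge C_p\wedge\s/p^k)$ for some $k$, where $\s/p^k$ is the Moore spectrum. Let $\gamma'\in\pi_2(DX\wedge\s/p^k)$ be the image of such a lift under the stable map $C_p\to\s^0$ determined by $C_p\to SG$. By Fact \ref{cokj}(b), the Hurewicz image of $\gamma'$ in $BP_*(DX)/p^k$ is killed by a power of $v_1$. This module is free over $BP_*/p^k$, so the Hurewicz image is zero. Thus $\gamma'$ has filtration at least $1$.

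Up to sign, $\alpha$ is the image of $\gamma'$ under
\[DX\wedge\s/p^k\longrightarrow\Sigma DX\xrightarrow{\ \Sigma Dh\ }\s^{2-2m}.\]
Both maps are zero in $BP$-homology for reasons of parity. By Fact \ref{cokj}(c), $\alpha$ has filtration at least $3$. In an even stem, the $E_2$-term for the sphere vanishes in odd filtrations. This completes the proof.
\end{proof}

\section{The stable homotopy type of stunted projective spaces}\label{stable}

Throughout this section, $p$ is an odd prime.

\subsection{A stable decomposition}
The suspension spectrum of $\CP^\infty$ splits $p$-locally into $p-1$ summands, each carrying the cells whose dimensions lie in one congruence class modulo $q$ \cite{MNT}. For $m\geq1$ and $N\geq0$, let $\Sigma^{2m}Y(m,N)$ be the subquotient of the appropriate summand formed by the cells of dimensions $2m,2m+q,\dots,2m+Nq$. Thus
\[Y(m,N)=\s^0\cup e^q\cup\dots\cup e^{Nq},\]
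and $\Sigma^{2m}Y(m,N)$ is the summand containing the bottom cell of $\CP_m^{m+(N+1)(p-1)-1}$. Since $P^1x^a=ax^{a+p-1}$, we have:
\begin{equation}\label{P1}
\text{if $p\mid m$, then $P^1$ is non-zero on $H^{kq}(Y(m,N);\F_p)$, $k<N$, exactly when $p\nmid k$.}
\end{equation}

\begin{lemma}\label{window}
Suppose that $\alpha\in\pi_{2m}^s$ is detected by a non-zero element of $\Ext^{2}(BP_*)$ and extends over $\Sigma^{2m}Y(m,N)$. Then $p$ divides $|\pi^0(\CP^n)|$ for
\[m\leq n\leq m+(N+1)(p-1)-1.\]
\end{lemma}
\begin{proof}
The extension gives a $p$-primary element of $\pi^0(\CP^n)$ which restricts to $f_m^*\alpha$ on $\CP^m$. No differential can hit $\Ext^2(BP_*)$, so $\alpha$ has filtration exactly $2$. By Fact \ref{cokj}(a) and Proposition \ref{detect}, $f_m^*\alpha\neq0$.
\end{proof}

Note that the extension hypothesis is empty for $N=0$.

Let $M=\s/p$, let $\iota:\s^0\to M$ be the inclusion of the bottom cell, and let $A:\Sigma^qM\to M$ be the Adams map, which induces multiplication by $v_1$. Let $V_j$ be the cofiber of $A^j$. In what follows, $V$ denotes $M$ or one of the $V_j$. Then $BP_*V=BP_*/I$, where $I=(p)$ or $I=(p,v_1^j)$ respectively.

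The next lemma is a vanishing line of the type studied by Miller and Wilkerson \cite{MW}. We give a proof because we need the intercept.

\begin{lemma}\label{vanish}
Suppose that $p$ divides $m$ and $N$, and put $W=D(Y(m,N)/\s^0)$. Then
\[\Ext^{2i+1,t}(BP_*(V\wedge W))=0\quad\text{for }t<(ip^2+p-N)q.\]
\end{lemma}
\begin{proof}
Filter $BP_*(V\wedge W)=BP_*(W)/I$ by the powers of the invariant ideal $(p,v_1,v_2,\dots)$. This filtration is finite in each degree. The $\Ext$ groups of its quotients are computed over $\F_p[t_1,t_2,\dots]$, the dual of the algebra $R$ of reduced powers. Each quotient is the tensor product of $H_*(W;\F_p)$ with a non-negatively graded comodule, and we filter the latter by degree.

By \eqref{P1}, the cells of $Y(m,N)/\s^0$ fall into blocks of $p$ consecutive cells joined by $P^1$. So $H^*(W;\F_p)$ is filtered by suspensions $\Sigma^dB$ with $d\geq-Nq$, where $B$ is the $R$-module with basis $b,P^1b,\dots,(P^1)^{p-1}b$ and $|b|=0$. It thus suffices to show that $\Ext_R^{2i+1,t}(B,\F_p)=0$ for $t<(ip^2+p)q$.

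We use the two spectral sequences of May \cite{May}. Filter $R$ and $B$ by powers of the augmentation ideal. The associated graded algebra of $R$ is the restricted enveloping algebra $U(L)$ of a restricted Lie algebra $L$ with basis dual to the elements $t_a^{p^k}$, $a\geq1$, $k\geq0$. Let $L'\subset L$ be the restricted ideal spanned by the basis elements with $(a,k)\neq(1,0)$. These have degree at least $pq$, so they act trivially on the associated graded module of $B$. This module is cyclic of dimension $p$, and is therefore $U(L)\otimes_{U(L')}\F_p$. By change of rings, $\Ext_R(B,\F_p)$ is a subquotient of $\Ext_{U(L')}(\F_p,\F_p)$. The latter is a subquotient of
\[\Lambda(h_{a,k})\otimes\F_p[b_{a,k}],\qquad(a,k)\neq(1,0),\]
where $h_{a,k}$ has bidegree $(1,2p^k(p^a-1))$ and $b_{a,k}$ has bidegree $(2,2p^{k+1}(p^a-1))$.

Measure internal degrees in units of $q$. Then $h_{1,1}$ has degree $p$, $h_{2,0}$ has degree $p+1$, and every other generator has degree at least $p^2$. A monomial of cohomological degree $2i+1$ contains an odd number $2l+1$ of exterior generators. If $l=0$, its degree is at least $ip^2+p$. If $l\geq1$, its degree is at least
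\[(i-l)p^2+(2p+1)+(2l-1)p^2>ip^2+p.\qedhere\]
\end{proof}

\begin{prop}\label{extend}
Suppose that $p$ divides $m$ and $N$, and that
\begin{equation}\label{bound}
a+N+1<p^3-p^2+p.
\end{equation}
Let $\xi\in\pi_{aq}(V)$. If the Hurewicz image of $\xi$ is the restriction to the bottom cell of a primitive element of $BP_{aq}(V\wedge DY(m,N))$, then $\xi$ extends to a map $\Sigma^{aq}Y(m,N)\to V$.
\end{prop}
\begin{proof}
With $W$ as above, consider the cofiber sequence
\[V\wedge W\to V\wedge DY(m,N)\to V\xrightarrow{\partial}\Sigma V\wedge W.\]
It induces a short exact sequence in $BP$-homology. We must show that $\partial\xi\in\pi_{aq-1}(V\wedge W)$ is zero. By hypothesis, the connecting homomorphism kills the Hurewicz image of $\xi$. Hence $\partial\xi$ has filtration at least $2$, by Fact \ref{cokj}(c).

Now $BP_*(V\wedge W)$ is concentrated in degrees divisible by $q$. So the only groups which can detect $\partial\xi$ are $\Ext^{lq+1,(a+l)q}$ with $l\geq1$. By Lemma \ref{vanish} with $i=l(p-1)$, such a group vanishes if
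\[a+l<l(p-1)p^2+p-N.\]
For $l=1$ this is \eqref{bound}, and the cases $l>1$ follow from it. Since the Adams--Novikov spectral sequence of a finite spectrum converges, $\partial\xi=0$.
\end{proof}

\subsection{Maps into generalized Moore spectra}
From now on, $x\in BP^2(\CP^\infty)$ also denotes the standard orientation, so that
\[BP_*(V\wedge D\CP^n_m)=x^m\,(BP_*/I)[x]\big/(x^{n+1}).\]
Restriction to the bottom cell takes the coefficient of $x^m$. Let $y=[p](x)$ be the $p$-series. Recall that
\begin{equation}\label{pseries}
y\equiv v_1x^p\pmod{p,\ x^{p+1}},\qquad y\equiv0\pmod{p,\ v_1,\ x^{p^2}}.
\end{equation}

\begin{lemma}\label{primitive}
Let $u\geq1$ be a power of $p$, let $c,e\geq0$, and suppose that $m=u(pc+p^2e)>0$. Let $V=V_j$ with $j\leq up$. If $c=0$, we also allow $V=M$. Then, for $N<up^2$, the series
\[z=\big(y^c\,x^{p^2e}\big)^u\]
defines a primitive element of $BP_{ucq}(V\wedge DY(m,N))$ whose restriction to the bottom cell is $v_1^{uc}$.
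\end{lemma}
\begin{proof}
We work modulo $I$. By \eqref{pseries}, $z=v_1^{uc}x^m+\cdots$. So $z$ lies in $BP_*(V\wedge D\CP_m^n)$ and has the stated restriction. It suffices to show that $z$ is primitive when $n<m+up^2(p-1)$.

An element is primitive if its images under the two unit maps $BP\to BP\wedge BP$ agree. Denote the images of $x$, $y$, $z$ under the first map by the same letters. The second map sends $x$ to a series $\phi(x)$ over $BP_*BP$, and $\phi(x)\equiv x\pmod{x^p}$ for degree reasons. Since $y$ is the pullback of $x$ along the degree $p$ self-map of $\CP^\infty$, the second map sends $y$ to $\phi(y)$. It therefore sends $z$ to
\[z'=z\cdot\Big(\frac{\phi(y)}{y}\Big)^{uc}\Big(\frac{\phi(x)}{x}\Big)^{up^2e}.\]
We are in characteristic $p$, so $z'-z$ lies in the ideal generated by $z\,x^{up^2(p-1)}$ and $z\,y^{u(p-1)}$. The second generator is needed only if $c\geq1$.

The first generator is divisible by $x^{m+up^2(p-1)}$. If $c\geq1$, the second generator equals
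\[y^{up}\cdot y^{u(c-1)}x^{up^2e}.\]
Since $v_1^{up}\in I$, it follows from \eqref{pseries} that $y^{up}$ is divisible by $x^{up^3}$. The remaining factor is divisible by $x^{m-up}$. As $p^3-p\geq p^2(p-1)$, we conclude that $z'\equiv z\pmod{x^{m+up^2(p-1)}}$.
\end{proof}

Combining Lemma \ref{primitive} with Proposition \ref{extend}, we obtain the following.

\begin{cor}\label{moore}
Let $u,c,e,m$ and $V$ be as in Lemma \ref{primitive}. Let $N$ be a multiple of $p$ with $N<up^2$ and $uc+N+1<p^3-p^2+p$. Then the composite $\s^{ucq}\xrightarrow{A^{uc}\iota}M\to V$ extends over $\Sigma^{ucq}Y(m,N)$. \qed
\end{cor}

\section{Smooth structures on \texorpdfstring{$\CP^n$}{CPn}}\label{smooth}

We begin by recalling the $\beta$-family at an odd prime $p$. Consider the connecting homomorphisms
\[\Ext^0(BP_*/(p,v_1^i))\xrightarrow{\ \delta_i\ }\Ext^1(BP_*/p)\xrightarrow{\ \delta\ }\Ext^2(BP_*).\]
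They satisfy $\delta_j(v_1^{j-i}w)=\delta_i(w)$ for $i\leq j$. If $t>0$, $p^k\mid t$ and $1\leq i\leq p^k$, then $v_2^t$ is primitive modulo $(p,v_1^i)$. One puts $\beta_{t/i}=\delta\delta_i(v_2^t)$ and $\beta_t=\beta_{t/1}$. The element $\beta_{t/i}$ lies in the stem $2m$, where
\begin{equation}\label{stem}
m=t(p^2-1)-i(p-1)-1.
\end{equation}

\begin{fact}\label{beta}\indent
\begin{itemize}
\item[(a)] (Miller--Ravenel--Wilson \cite[Theorem 2.6]{MRW}.) The elements $\beta_{t/i}$ just defined are non-zero. Moreover, $\beta_1$ is a permanent cycle (see \cite[\S4.4]{Rav}).
\item[(b)] (Oka \cite{Oka1,Oka2}.) Let $p\geq5$. There is a self-map inducing multiplication by $v_2^{sp}$ on $V_{p-1}$ for every $s\geq1$, and on $V_p$ for every $s\geq2$.
\item[(c)] (Belmont--Shimomura \cite{BS}.) Let $p=3$. There is a self-map of $V_8$ inducing multiplication by $v_2^9$, and hence one inducing $v_2^{9r}$ for every $r\geq1$.
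\end{itemize}
\end{fact}

\begin{lemma}\label{push}
Suppose that $V_k$ has a self-map inducing $v_2^t$, and let $1\leq i\leq j\leq k$. Let $b\geq0$ be such that $\beta_{(t+b)/i}$ is defined, and let $2m$ be its stem. Suppose that $\xi\in\pi_*(V_j)$ has Hurewicz image $v_1^{j-i}v_2^b$ and extends over the corresponding suspension of $Y(m,N)$. Then $p$ divides $|\pi^0(\CP^n)|$ for $m\leq n\leq m+(N+1)(p-1)-1$.
\end{lemma}
\begin{proof}
The factorization $A^k=A^{k-j}A^j$ gives a map $\Sigma^{(k-j)q}V_j\to V_k$ inducing multiplication by $v_1^{k-j}$. Compose it with the self-map and then with the projection of $V_k$ onto its top cell. By Fact \ref{cokj}(c), applied twice, the image of $\xi$ in $\pi^s_{2m}$ is detected, up to sign, by
\[\delta\delta_k(v_1^{k-i}v_2^{t+b})=\beta_{(t+b)/i}\neq0.\]
This image extends over $\Sigma^{2m}Y(m,N)$ because $\xi$ does. Now apply Lemma \ref{window}.
\end{proof}

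\subsection{The primes \texorpdfstring{$p\geq5$}{p>3}}
Let $\mathcal{I}(p,s)$ denote the set of integers $n$ satisfying the inequalities of Theorem B.

\begin{theorem}\label{large}
If $p\geq5$, $s\geq1$ and $n\in\mathcal{I}(p,s)$, then $p$ divides $|\pi^0(\CP^n)|$.
\end{theorem}
\begin{proof}
Put $T=s(p^3-p)$. We use Lemma \ref{push} with $t=sp$ and $b=0$. By Fact \ref{beta}(b), we may take $k=p-1$ if $s=1$, and $k=p$ if $s\geq2$.

First let $\xi$ be the bottom cell of $V_j$, with $i=j\in\{1,\dots,p-1\}$ and $N=0$. By \eqref{stem}, this gives $p-1$ adjacent intervals, which together cover
\[T-(p-1)^2-1\leq n\leq T-2.\]

Next let $i=1$, so that $m=T-p$. Write $m=pc+p^2e$ with $0\leq c\leq p-1$, and put $j=c+1$. We have $c\equiv-s-1\pmod p$. In particular $c=p-2$ if $s=1$, so $j\leq k$ in all cases. Take $u=1$ and $N=p(p-1)$. Then $N<p^2$ and
\[c+N+1\leq p^2<p^3-p^2+p.\]
By Corollary \ref{moore}, the class $\xi=A^c\iota\in\pi_{cq}(V_j)$ extends over $\Sigma^{cq}Y(m,N)$. Its Hurewicz image is $v_1^{j-1}$. Hence Lemma \ref{push} covers
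\[T-p\leq n\leq T+p(p-1)^2-2.\]
The two ranges together make up $\mathcal{I}(p,s)$.
\end{proof}

\subsection{The prime \texorpdfstring{$3$}{3}}
Here $q=4$, and the right hand side of \eqref{bound} is $21$. We need the following entries from the table of $3$-primary stable stems \cite[Table A3.2]{Rav}.

\begin{fact}\label{table}
Let $p=3$.
\begin{itemize}
\item[(a)] The classes $\beta_{3/2}$, $\beta_3$ and $\beta_6$ detect elements of order $3$ in $\pi^s_{38}$, $\pi^s_{42}$ and $\pi^s_{90}$ respectively.
\item[(b)] $\pi^s_{49}=\alpha_1\pi^s_{46}$, $\pi^s_{65}=\alpha_1\pi^s_{62}$ and $\pi^s_{50}=\Z/3\{\beta_1^5\}$. The groups $\pi^s_{51}$ and $\pi^s_{71}$ are cyclic, and equal to the image of $J$.
\item[(c)] $\pi^s_k=0$ for $k=24,25,53,57,58,61,69,70,73,77$.
\end{itemize}
\end{fact}

We also use two standard facts \cite[Chapter 5]{Rav}. The elements of $\Ext^1(BP_*)$ are permanent cycles. For every $k\geq0$, the class $A^k\iota\alpha_1\in\pi_{4k+3}(M)$ is detected by $v_1^kh_{1,0}\neq0$ in $\Ext^1(BP_*/3)$.

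The first half of the next lemma is closely related to the construction of the family $\beta_{(9r+3)/2}$ in \cite{BS}.

\begin{lemma}\label{v3}
Let $p=3$. There is a class $\xi\in\pi_{56}(V_3)$ with Hurewicz image $v_1^2v_2^3$. Moreover, $\pi_{71}(V_3)=0$.
\end{lemma}
\begin{proof}
By Fact \ref{table}(a), an element detected by $\beta_{3/2}$ lifts to a class $\zeta\in\pi_{39}(M)$. After changing $\zeta$ by a sign and by an element from the bottom cell, we may assume that it is detected by $\delta_2(v_2^3)$. Since $v_1^2\delta_2(v_2^3)=0$, the class $A^3\zeta\in\pi_{51}(M)$ has filtration greater than $1$.

Let $\tilde\beta_1\in\pi_{11}(M)$ be a lift of $\beta_1$. By Fact \ref{table}(b), $\pi_{51}(M)$ is spanned by $A^{12}\iota\alpha_1$, which has filtration $1$, and $\beta_1^4\tilde\beta_1$, which has higher filtration. So $A^3\zeta$ is a multiple of $\beta_1^4\tilde\beta_1$. But $A\beta_1\tilde\beta_1$ lies in $\pi_{25}(M)$, which is zero by Fact \ref{table}(c). Hence $A^4\zeta=0$.

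It follows that $A\zeta$ is the image of a class $\xi\in\pi_{56}(V_3)$ under $V_3\to\Sigma^{13}M$. For a suitable choice of sign, the Hurewicz image $w$ of $\xi$ satisfies
\[\delta_3(w)=v_1\delta_2(v_2^3)=\delta_3(v_1^2v_2^3).\]
The kernel of $\delta_3$ is the image of $\Ext^0(BP_*/3)=\F_3[v_1]$, and this image is zero in degree $56$. Thus $w=v_1^2v_2^3$.

Finally, consider the exact sequence
\[\pi_{59}(M)\xrightarrow{A^3}\pi_{71}(M)\to\pi_{71}(V_3)\to\pi_{58}(M).\]
By Fact \ref{table}, $\pi_{58}(M)=0$ and $\pi_{71}(M)\cong\Z/3$. The latter group is generated by $A^{17}\iota\alpha_1$, so the first map is onto.
\end{proof}

\begin{theorem}\label{three}
The order of $\pi^0(\CP^n)$ is divisible by $3$ in each of the following cases.
\begin{itemize}
\item[(a)] $72r-17\leq n\leq72r+10$, where $r\geq1$.
\item[(b)] $21\leq n\leq40$.
\item[(c)] $45\leq n\leq58$.
\item[(d)] $63\leq n\leq94$.
\item[(e)] $93\leq n\leq102$.
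\end{itemize}
\end{theorem}
\begin{proof}
In (a), (d) and (e) we use Lemma \ref{push} with $k=8$, as allowed by Fact \ref{beta}(c).

\textbf{Case (a):} Take $t=9r$ and $b=0$. The bottom cell of $V_j$, with $i=j\in\{1,\dots,8\}$ and $N=0$, covers $72r-17\leq n\leq72r-2$. For $i=1$ we have $m=72r-3=3\cdot2+9(8r-1)$. Corollary \ref{moore} applies with $u=1$, $c=2$, $j=3$ and $N=6$. This covers $72r-3\leq n\leq72r+10$.

\textbf{Case (b):} By Lemma \ref{window}, it suffices to extend $\beta_3\in\pi^s_{42}$ over $\Sigma^{42}Y(21,9)$. We do so one cell at a time. The obstruction on the cell $e^{4l}$ of $Y(21,9)$ lies in $\pi^s_{41+4l}$. For $l=1$ it vanishes, since that cell is attached trivially by \eqref{P1}. For $l=3,4,5,7,8,9$, the group is zero by Fact \ref{table}(c).

For $l=2$ and $l=6$, the cell is attached to the preceding one by $\pm\alpha_1$, again by \eqref{P1}. Changing the extension on the preceding cell by $\gamma\in\pi^s_{38+4l}$ therefore changes the obstruction by $\pm\alpha_1\gamma$. By Fact \ref{table}(b), the obstruction can be made zero in this way.

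\textbf{Case (c):} Apply Corollary \ref{moore} with $u=1$, $c=0$, $e=5$, $V=M$ and $N=6$. It extends $\iota$ to a map $Y(45,6)\to M$. Since $\beta_6\in\pi^s_{90}$ has order $3$, it extends over $\Sigma^{90}M$, and hence over $\Sigma^{90}Y(45,6)$. Now use Lemma \ref{window}.

\textbf{Case (d):} Apply Corollary \ref{moore} with $u=3$, $c=1$, $e=2$, $j=7$ and $N=15$. Then $m=63$, and the hypotheses read $7\leq9$, $15<27$ and $19<21$. So $A^3\iota\in\pi_{12}(V_7)$ extends over $\Sigma^{12}Y(63,15)$. As $\beta_{9/4}$ lies in the stem $2\cdot63$, Lemma \ref{push} applies with $t=9$, $b=0$ and $i=4$.

\textbf{Case (e):} Let $\xi\in\pi_{56}(V_3)$ be as in Lemma \ref{v3}. Let $z$ be the primitive of Lemma \ref{primitive} for $u=1$, $c=1$, $e=10$, $j=3$ and $N=3$, so that $m=93$. Since $v_1$ and $v_2^3$ are primitive modulo $(3,v_1^3)$, the element $v_1v_2^3z$ is primitive. Its restriction to the bottom cell is $v_1^2v_2^3$. Proposition \ref{extend} applies with $a=14$, because $14+3+1<21$. So $\xi$ extends over $\Sigma^{56}Y(93,3)$.

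The obstruction to extending further over $\Sigma^{56}Y(93,4)$ lies in $\pi_{71}(V_3)=0$. As $\beta_{12}$ lies in the stem $2\cdot93$, Lemma \ref{push} applies with $t=9$, $b=3$, $i=1$ and $N=4$.
\end{proof}

\subsection{The prime \texorpdfstring{$2$}{2}}
From the $2$-primary stable stems \cite[Table A3.3]{Rav} and Fact \ref{cokj}(a), we have
\begin{equation}\label{c2}
\pi_8(C_2)\cong\pi_{16}(C_2)\cong\Z/2,\qquad\pi_k(C_2)=0\quad\text{for }k=11,13,25,27,29.
\end{equation}

\begin{theorem}\label{two}
For $4\leq n\leq19$, the manifold $\CP^n$ admits an exotic smooth structure.
\end{theorem}
\begin{proof}
For each $m\in\{4,8,16\}$, we first choose $\alpha\in\pi_{2m}(C_2)$ of classical Adams filtration at most $3$. For $m=4$ we take the generator, since every non-zero element of $\pi^s_8$ has this property. For $m=8$ and $16$, the elements $\eta_4$ and $\eta_5$ have Adams filtration $2$ \cite{Mah}. In these stems, the image of $J$ is generated by a product $\eta\rho$, where $\rho\in\pi^s_{2m-1}$ does not have Hopf invariant one. So $\eta\rho$ has Adams filtration at least $3$. Using Fact \ref{cokj}(a), we take $\alpha$ congruent to $\eta_4$, respectively $\eta_5$, modulo the image of $J$.

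The Adams--Novikov filtration is at most the Adams filtration. Hence $f_m^*\alpha\neq0$ by Proposition \ref{detect}. By Lemma \ref{kervaire}, it remains to extend $\alpha:\s^{2m}\to C_2$ over $\CP^7_4$, $\CP^{15}_8$ and $\CP^{19}_{16}$ respectively.

\textbf{The case $m=4$:} Since $Sq^2x^4=0$, we have $\CP^5_4\simeq\s^8\vee\s^{10}$. The remaining obstructions vanish by \eqref{c2}.

\textbf{The cases $m=8$ and $16$:} The space $\CP_m^{m+3}$ is the Thom space of $m$ times the Hopf bundle over $\CP^3$. The Hopf bundle has order $24$ in $J(\CP^3)$ \cite{AW}, and we are in the stable range. So there is a $2$-local retraction $r:\CP_m^{m+3}\to\s^{2m}$, and $\alpha\circ r$ extends $\alpha$. This finishes the case $m=16$.

For $m=8$, let $\tau\in\pi_{23}(\s^{16})_{(2)}=\Z/16\{\sigma\}$ be the composite of $r$ with the attaching map of the $24$-cell. As $Sq^8x^8=\binom84x^{12}=0$, the class $\tau$ is an even multiple of $\sigma$. Since $\sigma$ is a suspension and $2\alpha=0$, we get $\alpha\circ\tau=0$. Thus $\alpha$ extends over $\CP_8^{12}$. The remaining obstructions vanish by \eqref{c2}.
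\end{proof}

\subsection{Proofs of the main results}\label{final}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{two} and Corollary \ref{odd}, it suffices to find an odd prime dividing $|\pi^0(\CP^n)|$ for each $n\geq19$. Lemma \ref{window}, applied to $\beta_1$ with $N=0$, covers $19\leq n\leq22$ for $p=5$ and $41\leq n\leq46$ for $p=7$. Together with Theorems \ref{large} and \ref{three}, this gives the following table.

\begin{center}
\begin{tabular}{|c|l||c|l|}
\hline
range of $n$ & source & range of $n$ & source\\
\hline
$19$--$22$ & $\beta_1$, $p=5$ & $635$--$922$ & $\mathcal{I}(7,2)$\\
$21$--$40$ & Theorem \ref{three}(b) & $919$--$946$ & Theorem \ref{three}(a), $r=13$\\
$41$--$46$ & $\beta_1$, $p=7$ & $943$--$1038$ & $\mathcal{I}(5,8)$\\
$45$--$58$ & Theorem \ref{three}(c) & $971$--$1258$ & $\mathcal{I}(7,3)$\\
$55$--$82$ & Theorem \ref{three}(a), $r=1$ & $1219$--$2418$ & $\mathcal{I}(11,1)$\\
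$63$--$94$ & Theorem \ref{three}(d) & $2039$--$4054$ & $\mathcal{I}(13,1)$\\
$93$--$102$ & Theorem \ref{three}(e) & $3859$--$5058$ & $\mathcal{I}(11,3)$\\
$103$--$198$ & $\mathcal{I}(5,1)$ & $4639$--$9246$ & $\mathcal{I}(17,1)$\\
$199$--$226$ & Theorem \ref{three}(a), $r=3$ & $6515$--$12994$ & $\mathcal{I}(19,1)$\\
$223$--$318$ & $\mathcal{I}(5,2)$ & $11659$--$23274$ & $\mathcal{I}(23,1)$\\
$299$--$586$ & $\mathcal{I}(7,1)$ & $20195$--$26674$ & $\mathcal{I}(19,3)$\\
$583$--$678$ & $\mathcal{I}(5,5)$ & & \\
\hline
\end{tabular}
\end{center}

These ranges cover $19\leq n\leq26674$. Now let $n\geq29^3=24389$, and let $p\geq29$ be the largest prime with $p^3\leq n$. By Nagura's theorem \cite{Nag}, there is a prime strictly between $a$ and $6a/5$ for every $a\geq25$. Hence
\[p^3\leq n<(6p/5)^3\leq2p^3-2p^2-2.\]
The interval $\mathcal{I}(p,1)$ runs from $p^3-p^2+p-2$ to $2p^3-2p^2-2$, so it contains $n$. Theorem \ref{large} completes the proof.
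\end{proof}

\begin{proof}[Proof of the Corollary]
By Theorem \ref{large} and Corollary \ref{odd}, the order of the group $H$ of Lemma \ref{exotic} is divisible by every prime $p\geq5$ with $p^3\leq n\leq2p^3-2p^2-2$. By the prime number theorem, the logarithm of the product of these primes is $(1-2^{-1/3}+o(1))\,n^{1/3}$. Since $1-2^{-1/3}>1/5$, the result follows from Lemma \ref{exotic}.
\end{proof}

\end{document}
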